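# Catalan positivity and cohomology vanishing for symplectic and orthogonal groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Blasiak, Morse and Pun proved that the Catalan functions of $GL_n$ are Schur positive, and Kato proved the corresponding cohomology vanishing. We prove both statements for $Sp_{2n}$ and $SO_{2n+1}$, for every root ideal and every dominant weight. We also prove them for $SO_{2n}$ under one sign condition. In particular, Broer's vanishing problem for vector bundles on $T^*(G/P)$ has a positive answer for $Sp_{2n}$ and $SO_{2n+1}$. The type A statements follow from the symplectic case.

## 1. Introduction

Let $G$ be a connected complex reductive group, $B$ a Borel subgroup, and $\Delta^+$ the set of roots of $B$. A *root ideal* is an upper order ideal $\Psi\subset\Delta^+$. Its root spaces span a $B$-submodule $\mathfrak u_\Psi\subset\mathfrak g$. Put $Y_\Psi=G\times^B\mathfrak u_\Psi$. Write $L_\mu$ for the line bundle $G\times^B\mathbb C_{-\mu}$ and for its pullback to $Y_\Psi$. For dominant weights $\lambda,\mu$, define

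$$\prod_{\alpha\in\Psi}\frac1{1-qe^\alpha}=\sum_\gamma \mathcal P_\Psi(\gamma;q)e^\gamma,\qquad K^\Psi_{\lambda\mu}(q)=\sum_{w}\operatorname{sgn}(w)\,\mathcal P_\Psi\big(w(\lambda+\rho)-\mu-\rho;q\big),$$

where $w$ runs over the Weyl group. The polynomial $K^\Psi_{\lambda\mu}(q)$ is the graded multiplicity of $V_\lambda^*$ in $\sum_i(-1)^iH^i(Y_\Psi,L_\mu)$ [P2, §3]. So vanishing of higher cohomology implies that its coefficients are nonnegative. For $GL_n$ and partitions $\lambda,\mu$, these polynomials are the Schur coefficients of the Catalan function $H(\Psi;\mu)$.

### Previous results

Broer [Bro2] raised the vanishing problem when $\mathfrak u_\Psi$ is the nilradical of a parabolic subalgebra. For $GL_n$, Chen and Haiman [Ch] conjectured positivity and vanishing for all $\Psi$ and all dominant $\mu$. Blasiak, Morse and Pun [BMP] proved positivity, with a tableau formula. Kato [Ka] proved vanishing, and Grantcharov [Gr] gave a further proof in the parabolic case.

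Outside type A, the results known to me restrict the ideal or the weight. Vanishing holds in the following cases:

- $\Psi=\Delta^+$ (Broer [Bro1]).
- $\Psi$ is parabolic and $\mu$ is a character of the parabolic subgroup (Broer [Bro2]). Hague [Ha] treats some further parabolic cases.
- $\mu-\rho+\sum_{\alpha\in\Delta^+\setminus\Psi}\alpha$ is dominant, or a variant of this bound holds (Panyushev [P2]).

The recent papers [Gr] and [GLS] record the parabolic statement for all dominant weights only in type A.

### The new result

Use the standard coordinates $\mu=\sum\mu_a\epsilon_a$. For a root ideal of $SO_{2n}$, let $c_\pm(\Psi)$ be the number of $a<n$ with $\epsilon_a\pm\epsilon_n\in\Psi$.

**Theorem 1.** *Let $G$ be $GL_n$, $Sp_{2n}$, $SO_{2n+1}$ or $SO_{2n}$. Let $\Psi$ be any root ideal and $\mu$ any dominant weight of $G$. If $G=SO_{2n}$, assume that $\big(c_+(\Psi)-c_-(\Psi)\big)\mu_n\ge0$. Then*

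$$H^i(Y_\Psi,L_\mu)=0\quad\text{for all } i>0.$$

*Consequently $K^\Psi_{\lambda\mu}(q)\in\mathbb Z_{\ge0}[q]$ for all dominant $\lambda$.*

For parabolic $\Psi$, push forward along $Y_\Psi\to T^*(G/P)$ and apply the Borel–Weil–Bott theorem on the fibres. This gives the following.

**Corollary 2.** *Let $G$ be $Sp_{2n}$ or $SO_{2n+1}$, and let $P\supset B$ be any parabolic subgroup. Let $V_P(\mu)$ be an irreducible $P$-module whose highest weight $\mu$ is $G$-dominant. Then the pullback of $G\times^PV_P(\mu)^*$ to $T^*(G/P)$ has no higher cohomology.*

Theorem 1 does not cover exceptional groups, half-integral weights of spin groups, or the remaining sign for $SO_{2n}$. It gives no tableau formula.

### Method

A nilpotent $x\in\mathfrak g$ determines a Hermitian form over $\mathbb C((z))$, given by the operator $z-x$. We use this form to dominate $Y_\Psi$ by a variety of chains of affine flags (§5). Two statements then suffice.

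1. A degeneration of the diagonal reduces dominant line bundles to the trivial bundle on affine Schubert varieties (§2).
2. For the trivial bundle, a minimal counterexample can be moved to a Schubert variety stable under $GL_N(\mathbb C[[z]])$. There it contradicts the rationality of the singularities of normalized nilpotent orbit closures (§§3–4).

The lattice construction adapts the type A constructions of Lusztig [Lu], Kato and Grantcharov. Proposition 3 is an affine version of arguments of Mathieu [Ma] and Brion [Bri]. Iwahori orbits on loop spaces of symmetric varieties are studied in general in [CY]; the facts we need about them are proved here. The proof does not use the results of [BMP] or [Ka].

**Conventions.** Pullbacks and restrictions of complexes are derived. For a complex $C$, write $C\le0$ if $H^i(C)=0$ for all $i>0$. By Nakayama's lemma, a perfect complex is $\le0$ near a point if and only if its derived fibre at that point is $\le0$.

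## 2. Affine Schubert varieties

Let $V=\mathbb C^N$ with $N\ge2$, and put $\mathbb O=\mathbb C[[z]]$, $\mathbb K=\mathbb C((z))$ and $\Lambda=V\otimes\mathbb O$. The *index* of an $\mathbb O$-lattice $M\subset V\otimes\mathbb K$ is $\dim(M/z^c\Lambda)-\dim(\Lambda/z^c\Lambda)$ for $c\gg0$.

The affine flag variety $Fl$ of $SL_N$ consists of the increasing chains of lattices $M=(M_a)_{a\in\mathbb Z}$ such that $M_a$ has index $a$ and $M_{a+N}=z^{-1}M_a$. Its base point $M^\circ$ is given by $M^\circ_a=\Lambda+z^{-1}\langle e_1,\dots,e_a\rangle$ for $0\le a\le N$.

The group $\mathcal G=\{g\in GL_N(\mathbb K):\det g\in\mathbb O^\times\}$ acts transitively on $Fl$. Let $I$ be the stabilizer of $M^\circ$. A *standard parahoric* is the stabilizer of a nonempty set of the lattices $M^\circ_a$. Examples are $\mathbf G=GL_N(\mathbb O)$ and the minimal parahorics $P_s$.

Let $W$ be the affine Weyl group, $*$ its Demazure product, and $w_\circ$ the longest element of $S_N$. Write $C_w\subset X_w$ for Schubert cells and varieties, and $C^v\subset X^v$ for the opposite ones. Put $X^v_w=X^v\cap X_w$. Let $\mathbf T$ be the product of the diagonal torus and the loop rotations.

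Let $D_a$ be the line bundle whose fibre at $M$ is $\det(M_a/z^c\Lambda)^{-1}$, for $c\gg0$. It is globally generated on each $X_w$. Call a line bundle *dominant* if it is a tensor product, possibly empty, of bundles $D_a$.

We use three known facts.

**(F1)** Each $X_w$ is normal with rational singularities. The multiplication map $\mathrm{mult}:X_u\tilde\times X_v\to X_{u*v}$ from the twisted product satisfies $R\,\mathrm{mult}_*\mathcal O=\mathcal O$ [Ku, Ch. 8].

**(F2)** Fix $w$, and call a reduced union of varieties $X^v_w$ an *upper union*. The scheme-theoretic intersection of two upper unions is reduced. If $Z$ is an upper union, possibly empty, and $L$ is dominant, then $H^{>0}(X_w,\mathcal I_Z\otimes L)=0$.

Indeed, in characteristic $p$, Mathieu's Frobenius splitting of $X_w$ is compatible with $X_w\setminus C_w$ and with all $X_w^v$ [KS, Prop. 5.3 and its proof]. The set $X_w\setminus C_w$ supports an ample Cartier divisor and contains no $X^v_w$. For large $p$, the assertions follow from [BK, Prop. 1.2.1, Thms. 1.4.8 and 1.4.10]. They pass to characteristic zero by [BK, §1.6].

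**(F3)** Each fixed point $x\le w$ has a $\mathbf T$-stable affine neighbourhood $U_x\subset X_w$ with an equivariant isomorphism $U_x\cong C_x\times(C^x\cap X_w)$. This isomorphism is the identity on the two axes. For $u\le w$, it identifies $U_x\cap X^v_u$ with $(C_x\cap X^v)\times(C^x\cap X_u)$. See [KWY], and [BH] for Kac–Moody groups.

Call a perfect complex $\mathcal F$ on $X_w$ *good* if $R\Gamma(X_v,\mathcal F)\le0$ for every $v\le w$.

**Proposition 3.** *If $\mathcal F$ is good and $L$ is dominant, then $\mathcal F\otimes L$ is good.*

*Proof.* Goodness passes to Schubert subvarieties, so it suffices to show that $R\Gamma(X_w,\mathcal F\otimes L)\le0$. Let $\xi^v_u$ be the ideal sheaf of $\partial^v_u=\bigcup_{v'>v}X^{v'}_u$ in $X^v_u$. By (F2),

$$H^{>0}(\xi^v_u\otimes L)=0,\qquad \chi_{\mathbf T}(\xi^v_u)=\delta_{uv}.\tag{1}$$

For the second formula, note that every nonempty upper union in $X_u$ is connected, because all its components contain $u$. Consider the reduced scheme

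$$\Gamma=\bigcup_{v\le w}X_v\times X^v_w\subset X_w\times X_w .$$

*Step 1: $\mathcal O_\Gamma$ has a filtration with quotients $\mathcal O_{X_v}\boxtimes\xi^v_w$.*

List the elements $v_1,v_2,\dots$ below $w$ in an order refining the Bruhat order. Put $Z_k=\bigcup_{j>k}X_w^{v_j}$, and give $\Gamma_k=\Gamma\cap(X_w\times Z_k)$ its reduced structure. For $v=v_k$ we have $\Gamma_{k-1}=\Gamma_k\cup(X_v\times X^v_w)$.

The scheme $\Gamma_k\cap(X_v\times X_w^v)$ contains $X_v\times\partial^v_w$. It is contained in $X_v\times(X^v_w\cap Z_k)$, which equals $X_v\times\partial^v_w$ by (F2). Hence the kernel of $\mathcal O_{\Gamma_{k-1}}\to\mathcal O_{\Gamma_k}$ is $\mathcal O_{X_v}\boxtimes\xi^v_w$.

*Step 2: $\Gamma$ has the same Hilbert polynomial as the diagonal.*

Consider the following $\mathbf T$-characters, viewed as rational functions and taken to be zero when the variety is empty:

- $a(v,x)$ is the character of the ideal of $\bigcup_{v'>v}(C_x\cap X^{v'})$ in $\mathbb C[C_x\cap X^v]$;
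- $b(x,u)$ is the character of $\mathbb C[C^x\cap X_u]$;
- $c(x)$ is the character of $\mathbb C[C_x]$.

Let $A$ be an equivariant line bundle, with fibre character $A_x$ at $x$. The localization formula $\chi_{\mathbf T}(\mathcal E)=\sum_x\operatorname{ch}\Gamma(U_x,\mathcal E)$ and (F3) give

$$\chi_{\mathbf T}(X_v,A)=\sum_yc(y)A_y\,b(y,v),\qquad \chi_{\mathbf T}(\xi^v_u\otimes A)=\sum_xa(v,x)A_x\,b(x,u).$$

By (1), the square matrices $a$ and $b$ satisfy $ab=1$. Hence $ba=1$, and

$$\sum_v\chi_{\mathbf T}(X_v,A)\,\chi_{\mathbf T}(\xi^v_w\otimes A)=\sum_xc(x)A_x^2\,b(x,w)=\chi_{\mathbf T}(X_w,A^2).$$

By Step 1, the left side is $\chi_{\mathbf T}(\Gamma,A\boxtimes A)$. Now let $A$ run over the powers of an ample bundle.

*Step 3: degeneration.*

Choose a cocharacter $\gamma$ of $\mathbf T$ that is positive on all affine simple roots. The graphs of $\gamma(t)$, for $t\ne0$, extend to a flat family of subschemes of $X_w\times X_w$ over $\mathbb A^1$.

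Take $y\in C_v$ and $y'\in C^v\cap X_w$. In the chart (F3), put $x_t=(y,\gamma(t)^{-1}y')$. Then $(x_t,\gamma(t)x_t)\to(y,y')$ as $t\to0$. So the special fibre contains $\Gamma$, and by Step 2 it equals $\Gamma$.

By Step 1, $R\Gamma(\Gamma,\mathcal F\boxtimes L)$ is an iterated extension of the complexes $R\Gamma(X_v,\mathcal F)\otimes R\Gamma(\xi^v_w\otimes L)$. These are $\le0$ by (1). Semicontinuity gives $R\Gamma(X_w,\mathcal F\otimes\gamma(t)^*L)\le0$ for general $t$. Finally, $\gamma(t)^*L\cong L$. ∎

A *tower* is a smooth projective variety $Z=P_0\times^IP_1\times^I\cdots\times^IP_m/I$, where the $P_j$ are standard parahorics. Define $f_j:Z\to Fl$ by $f_j[p_0,\dots,p_m]=p_0\cdots p_jM^\circ$. The image of $f_j$ is a Schubert variety. Call a line bundle on $Z$ *dominant* if it has the form $\mathcal L=\bigotimes_j f_j^*L_j$ with all $L_j$ dominant.

**Corollary 4.** *If $\mathcal F$ is good on $f_m(Z)$ and $\mathcal L$ is dominant, then $R\Gamma(Z,f_m^*\mathcal F\otimes\mathcal L)\le0$.*

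*Proof.* The complex $\mathcal F'=\mathcal F\otimes L_m$ is good by Proposition 3. This settles the case $m=0$.

For $m>0$, let $p$ be the projection of $f_m(Z)$ onto its image in $\mathcal G/P_m$. It is a fibre bundle with fibre $P_m/I=X_u$, for some $u\in W$. Put $\mathcal F''=p^*Rp_*\mathcal F'$. For $X_v\subset f_{m-1}(Z)$, base change and (F1) give

$$R\Gamma(X_v,\mathcal F'')=R\Gamma(X_v\tilde\times X_u,\mathrm{mult}^*\mathcal F')=R\Gamma(X_{v*u},\mathcal F')\le0.$$

So $\mathcal F''$ is good on $f_{m-1}(Z)$. The direct image of $f_m^*\mathcal F'$ on the tower without its last factor is $f_{m-1}^*\mathcal F''$. Apply induction on $m$. ∎

## 3. Hermitian forms

Give $V$ a nondegenerate symmetric or skew bilinear form with $\langle e_a,e_b\rangle\neq0$ exactly when $a+b=N+1$. Let $\mathfrak g$ be the Lie algebra of its isometry group. Put $\sigma=1$ in the skew case and $\sigma=-1$ in the symmetric case. Extend the form $\mathbb K$-bilinearly, and write $\bar f(z)=f(-z)$.

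Let $\mathcal H$ be the complex vector space of forms $h$ on $V\otimes\mathbb K$ that are $\mathbb K$-linear in the first variable and satisfy $h(v,u)=\sigma\overline{h(u,v)}$. The group $\mathcal G$ acts by $(gh)(u,v)=h(g^{-1}u,g^{-1}v)$. Put

$$\mathcal H_c=\{h:h(\Lambda,\Lambda)\subset z^c\mathbb O\},\qquad \mathcal H^\circ=\{h:\operatorname{ord}_z\det(h(e_a,e_b))=N\}.$$

The set $\mathcal H^\circ$ is $\mathcal G$-stable. A *lattice in $\mathcal H$* is a complex subspace lying between $\mathcal H_c$ and $\mathcal H_{-c}$ for some $c$.

For $x\in\mathfrak g$, define

$$h_x(u,v)=\langle(z-x)u,\bar v\rangle .$$

Then $h_x\in\mathcal H_0$. The order of its determinant is at most $N$, with equality exactly when $x$ is nilpotent. In that case its elementary divisors give the Jordan type of $x$.

**Lemma 5.** *If $x$ is nilpotent, then $\mathcal H_0=\mathfrak{gl}_N(\mathbb O)\cdot h_x+\{h_y-h_0:y\in\mathfrak g\}$. Hence, modulo any power of $z$, the map $\mathbf G\times\mathfrak g\to\mathcal H_0$, $(g,x)\mapsto gh_x$, is smooth wherever $x$ is nilpotent.*

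*Proof.* Write $k\in\mathcal H_0$ as $k(u,v)=\langle Au,\bar v\rangle$, with $A=\sum_{j\ge0}A_jz^j$. Since $x$ is nilpotent, $A=(z-x)Q+C$ with $Q\in\mathfrak{gl}_N(\mathbb O)$ and $C=\sum_jx^jA_j$ constant. Averaging with $k(u,v)=\sigma\overline{k(v,u)}$ gives

$$k(u,v)=\tfrac12\big(h_x(Qu,v)+h_x(u,Qv)\big)+\langle C'u,\bar v\rangle,$$

with $C'$ constant. The last term lies in $\mathcal H$, which means that $C'\in\mathfrak g$. ∎

**Lemma 6.** *Let $\mathcal A$ be an $I$-stable lattice in $\mathcal H$.*

1. *For every sufficiently small lattice $\mathcal A'$, we have $h+\mathcal A'\subset Ih$ for all $h\in\mathcal A\cap\mathcal H^\circ$.*
2. *The set $\mathcal A\cap\mathcal H^\circ$ is a finite union of $I$-orbits.*

*Proof.* By Cramer's rule, the inverse Gram matrices of these forms have uniformly bounded poles. So if $\mathcal A'$ is small, each $k\in\mathcal A'$ has the form $h(b\,\cdot,\cdot)$, where $b\in z\mathfrak{gl}_N(\mathbb O)$ is self-adjoint for $h$. The element $g=(1+b)^{1/2}\in I$ satisfies $h(g\,\cdot,g\,\cdot)=h+k$. This proves (1).

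For (2) we use Richardson's tangent space argument [Ri]. The group $I\times I$ acts on all sesquilinear forms, one factor on each variable. By the Bruhat decomposition, $\mathcal A\cap\mathcal H^\circ$ meets only finitely many orbits $\Omega$ of this group. Work modulo a high power of $z$.

A tangent vector to $\Omega\cap\mathcal H$ at $h$ has the form $h(b_1\cdot,\cdot)+h(\cdot,b_2\cdot)$ with $b_1,b_2\in\operatorname{Lie}I$. It lies in $\mathcal H$, so it is unchanged when $b_1$ and $b_2$ are exchanged. We may therefore replace both by their average, which shows that the vector is tangent to $Ih$. Thus every $I$-orbit in $\Omega\cap\mathcal H$ is open, and there are finitely many. ∎

For $M\in Fl$, define a lattice in $\mathcal H$ by

$$\mathcal U(M)=\{h:h(M_a,M_{N-a})\subset\mathbb O\ \text{ for all }a\in\mathbb Z\}.$$

We have $\mathcal U(gM)=g\,\mathcal U(M)$. Every $h\in\mathcal U(M)$ satisfies $h(M_0,M_0)\subset z\mathbb O$, so its determinant has order at least $N$. Equality occurs for the form $h_0=z\langle\cdot,\bar\cdot\rangle\in\mathcal U(M^\circ)$.

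**Truncation.** Given $w$, choose lattices $\mathcal A'\subset\mathcal A$ with $\mathcal A'\subset\mathcal U(M)\subset\mathcal A$ for all $M\in X_w$. We always take them stable under $I$, or under the parahoric being used. We take $\mathcal A'$ small enough for Lemma 6, and small enough that $\det h \bmod z^{N+1}$ is well defined on $E=\mathcal A/\mathcal A'$. All groups then act through linear algebraic quotients.

The spaces $\mathcal U(M)/\mathcal A'$ form a subbundle $\mathcal U_w\subset X_w\times E$. Let $\pi_w:\mathcal U_w\to E$ be the projection, and put

$$S_w=\Big\{h\in\mathcal A\cap\mathcal H^\circ:\ h+\mathcal A'\in\operatorname{Supp}\bigoplus_{i>0}R^i\pi_{w*}\mathcal O\Big\}.$$

Enlarging $\mathcal A$ composes $\pi_w$ with a closed embedding. Shrinking $\mathcal A'$ is a faithfully flat base change. So $S_w$ does not depend on the choices. It is a finite union of $I$-orbits.

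For any nonempty finite union $S$ of $I$-orbits in $\mathcal H^\circ$, put

$$\dim S=\dim(S/\mathcal A')-\dim(\mathcal U(M^\circ)/\mathcal A')\in\mathbb Z.$$

This is also independent of the choices. Since $S_w$ lies over the image of $\pi_w$,

$$\dim S_w\le\ell(w)\quad\text{if }S_w\ne\emptyset.\tag{2}$$

## 4. Vanishing over the space of forms

We will show that every $S_w$ is empty.

Let $\widetilde{\mathcal U}_w$ be the pullback of $\mathcal U_w$ to a Bott–Samelson resolution of $X_w$. By (F1), its structure sheaf has the same derived direct image on $E$ as that of $\mathcal U_w$. Let $\widetilde{\mathcal U}_w\to\Sigma_w\to E$ be the Stein factorization. The variety $\Sigma_w$ is normal.

**Lemma 7.** *The group $I$ has a dense orbit in $\Sigma_w$, and the general fibre of $\widetilde{\mathcal U}_w\to\Sigma_w$ is rationally connected.*

*Proof.* The image of $\pi_w$ is irreducible, and $\mathcal H^\circ$ cuts out a nonempty open subset of it. By Lemma 6 the image has a dense $I$-orbit. So does its finite cover $\Sigma_w$.

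For the second assertion, use induction on $\ell(w)$. The case $w=e$ is trivial. Let $w=sw'$, where $s$ is the first letter of the chosen reduced word. Our map factors as

$$\widetilde{\mathcal U}_w=P_s\times^I\widetilde{\mathcal U}_{w'}\longrightarrow P_s\times^I\Sigma_{w'}\longrightarrow\Sigma_w .$$

The first arrow has rationally connected general fibres, by induction. The middle variety has a dense $P_s$-orbit. So the general fibre of the second arrow, which is irreducible, has a dense orbit under a linear algebraic group. It is therefore unirational.

A proper variety that dominates a rationally connected variety, with rationally connected general fibre, is rationally connected [GHS, Cor. 1.3]. Apply this to the general fibre of the composite. ∎

**Lemma 8.** *If $w_\circ*w=w$, then $S_w=\emptyset$.*

*Proof.* In this case $X_w$ is $\mathbf G$-stable. Take $E=\mathcal H_{-c}/\mathcal H_{c'}$, with $(-1)^c=\sigma$ and $c'\gg c\gg0$. The map $\pi_w$ is $\mathbf G$-equivariant, and its image is the closure $\overline O$ of a $\mathbf G$-orbit $O$ of forms in $\mathcal H^\circ$. Fix $h\in\mathcal H^\circ$ lying in $\overline O$.

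*Claim: at $h$, the pair $(\overline O,O)$ is smoothly equivalent to a nilpotent orbit closure in a symplectic Lie algebra, together with its open orbit.*

Let $\mathrm{Herm}_r$ be the space of $\mathbb O$-valued forms of sign $+1$ on $\mathbb O^r$, taken modulo $z^{c+c'}$. Multiplication by $z^c$ identifies $E$ with $\mathrm{Herm}_N$. The forms in $\mathcal H^\circ$ become those whose determinant has order $k=(c+1)N$.

A nondegenerate integral form of sign $+1$ is an orthogonal sum of lines $(z^{2j})$ and planes $z^{2j+1}\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. To see this, note that its leading coefficient is symmetric in even degree and skew in odd degree. Split off a line or plane on which that coefficient is nondegenerate. Remove the higher terms on this summand by the square root argument of Lemma 6, and repeat.

Hence orbits with determinant of order $k$ are classified by their elementary divisors. These form a partition of $k$ in which every odd part has even multiplicity. The same partitions classify the nilpotent orbits of $\mathfrak{sp}_k$.

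Put $\mathbf G'=GL_{N+k}(\mathbb O/z^{c+c'})$, and consider the maps

$$\mathbf G'\times\mathrm{Herm}_N\longrightarrow\mathrm{Herm}_{N+k}\longleftarrow\mathbf G'\times\mathfrak{sp}_k$$

given by $(g,h')\mapsto g(h'\oplus1_k)$ and $(g,x)\mapsto g(h_x\oplus1_N)$.

The tangent space to the orbit of a form $h'\oplus1$ contains every form that vanishes on the first summand. So the first map is smooth. Together with Lemma 5, this also shows that the second map is smooth wherever $x$ is nilpotent.

Under either map, the preimage of the orbit labelled by a partition of $k$ is $\mathbf G'$ times the orbit with the same label. Also, $h\oplus1_k$ is the image of some $(g,x)$ with $x$ nilpotent. Smooth pullback commutes with closure, so the claim follows.

The boundary of a nilpotent orbit has codimension at least two in its closure. By Hinich [Hi] and Panyushev [P1], the normalization of the closure is Gorenstein with rational singularities. By the claim, both statements hold for $\overline O$ near $h$. In particular, its normalization is log terminal there [KM, Cor. 5.24].

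The finite map $\Sigma_w\to\overline O$ is étale over $O$, by equivariance. So near $h$ the induced map to the normalization is étale in codimension one. Therefore $\Sigma_w$ is log terminal over a neighbourhood of $h$, and has rational singularities there [KM, Prop. 5.20, Thm. 5.22].

We now use Kollár's theorem [Ko, Thm. 7.1]. Let $f$ be a projective surjection from a smooth variety onto a variety with rational singularities. If the general fibre $F$ is connected and $H^{>0}(F,\mathcal O_F)=0$, then $R^{>0}f_*\mathcal O=0$. (The quasi-projective case reduces to the projective one by resolving the base and compactifying.)

By Lemma 7, this theorem applies to $\widetilde{\mathcal U}_w\to\Sigma_w$ over a neighbourhood of $h$. Hence $h\notin S_w$. ∎

**Lemma 9.** *For every simple reflection $s$, we have $(P_sS_w)\setminus S_w\subset S_{s*w}$.*

*Proof.* By (F1), $R\pi_{s*w\,*}\mathcal O$ is the derived direct image of $\mathcal O$ under

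$$P_s\times^I\mathcal U_w\longrightarrow P_s\times^IE\cong\mathbb P^1\times E\xrightarrow{\ p\ }E.$$

Let $\mathcal R^i$ be the $i$-th direct image under the first arrow. Its support consists of the pairs $(gI,h)$ with $g^{-1}h\in\operatorname{Supp}R^i\pi_{w*}\mathcal O$. Since $R^jp_*=0$ for $j\ge2$, the Leray spectral sequence gives surjections $R^i\pi_{s*w\,*}\mathcal O\to p_*\mathcal R^i$.

Let $h\in(P_sS_w)\setminus S_w$. For some $i>0$, the support of $\mathcal R^i$ meets $\mathbb P^1\times\{h\}$. It does not contain $(I,h)$, so this intersection is finite. The support is therefore finite over a neighbourhood of $h$. It follows that $(p_*\mathcal R^i)_h\neq0$. ∎

**Lemma 10.** *Let $O_0\subset\mathcal H^\circ$ be an $I$-orbit. There are simple reflections $s_1,\dots,s_r$ and $I$-orbits $O_1,\dots,O_r$ such that*

$$O_j\subset P_{s_j}O_{j-1},\qquad\dim O_j=\dim O_{j-1}+1,$$

*and the sequence $s_1,\dots,s_r$ ends with a reduced word for $w_\circ$.*

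*Proof.* For an arbitrary sequence $s_1,\dots,s_r$, let $O_j$ be the dense $I$-orbit in $P_{s_j}O_{j-1}$. It exists by Lemma 6. Either $\dim O_j=\dim O_{j-1}+1$, or $O_j=O_{j-1}$. In the second case call the step *stationary*. The orbit $O_r$ is dense in $P_{s_r}\cdots P_{s_1}O_0$.

We first estimate the orbit of a diagonal form $d\in\mathcal H^\circ$ whose entries have orders $\kappa_1,\dots,\kappa_N$. The tangent space to $Id$ contains all forms with

- $(a,b)$ entry in $z^{\min(\kappa_a,\kappa_b)+1}\mathbb O$ for $a<b$, and
- $(a,a)$ entry in $z^{\kappa_a}\mathbb C[[z^2]]$.

Since $\sum\kappa_a=N$, this gives

$$\dim Id\ \ge\ -\sum_{a<b}\min(\kappa_a,\kappa_b)-C_1\ =\ \tfrac12\sum_{a<b}|\kappa_a-\kappa_b|-C_2,\tag{3}$$

with constants depending only on $N$.

Fix integers $\nu_1>\dots>\nu_N$ with sum zero. The matrix $z^\nu$ represents a translation $y\in W$ of length $l=\sum_{a<b}(\nu_a-\nu_b)$. Since $\nu$ is regular and dominant, $y$ has a reduced word that begins or ends with a reduced word for $w_\circ$.

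Hermitian forms over $\mathbb K$ can be diagonalized. So there are $g\in\mathcal G$ and a diagonal form $d\in gO_0$. Choose a sequence whose product of parahorics contains $g$. Follow it by $k$ copies of the above word for $y$, each read from right to left.

The resulting set $P_{s_r}\cdots P_{s_1}O_0$ contains the diagonal form $z^{k\nu}d$, whose entries have orders $\kappa_a-2k\nu_a$. By (3), $\dim O_r\ge kl-C_3$, with $C_3$ independent of $k$. Since $r-kl$ is constant, the number of stationary steps is bounded independently of $k$.

For large $k$, some copy of the word for $y$ therefore contains no stationary step. End the sequence just after the word for $w_\circ$ in that copy, and delete all stationary steps. ∎

**Proposition 11.** *$S_w=\emptyset$ for every $w\in W$.*

*Proof.* Suppose not. By (2), we may choose $w$ with $S_w\neq\emptyset$ for which $\delta=\ell(w)-\dim S_w$ is minimal. Let $O_0\subset S_w$ be an orbit of maximal dimension, and apply Lemma 10. Put $u_0=w$ and $u_j=s_j*u_{j-1}$. We claim that

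$$O_j\subset S_{u_j}\quad\text{and}\quad\ell(u_j)-\dim O_j\le\delta .$$

This holds for $j=0$. If it holds for $j-1$, the minimality of $\delta$ gives

$$\dim S_{u_{j-1}}\le\ell(u_{j-1})-\delta\le\dim O_{j-1}<\dim O_j.$$

So $O_j$ is disjoint from $S_{u_{j-1}}$, and Lemma 9 gives $O_j\subset S_{u_j}$. The claimed inequality follows from $\ell(u_j)\le\ell(u_{j-1})+1$.

Thus $S_{u_r}\ne\emptyset$. But $w_\circ*u_r=u_r$, which contradicts Lemma 8. ∎

**Theorem 12.** *Let $Z$ be a tower with $f_m(Z)=X_w$, and let $\mathcal L$ be a dominant line bundle on $Z$. Put $\mathcal U_Z=f_m^*\mathcal U_w$, with projection $\pi:\mathcal U_Z\to E$. Then, for $i>0$, the sheaf $R^i\pi_*\mathcal L$ vanishes at every point of $\mathcal A\cap\mathcal H^\circ$.*

*Proof.* The subbundle $\mathcal U_w\subset X_w\times E$ is cut out by a regular section of the bundle with fibres $\mathcal A/\mathcal U(M)$. For $h\in\mathcal A\cap\mathcal H^\circ$, let $\mathcal F_h$ be the restriction of its Koszul complex to $X_w\times\{h\}$.

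By base change, $R\Gamma(X_v,\mathcal F_h)$ is the derived fibre of $R\pi_{v*}\mathcal O$ at $h$. So $\mathcal F_h$ is good, by Proposition 11.

In the same way, the derived fibre of $R\pi_*\mathcal L$ at $h$ is $R\Gamma(Z,f_m^*\mathcal F_h\otimes\mathcal L)$. It is $\le0$ by Corollary 4. Nakayama's lemma finishes the proof. ∎

## 5. Proof of Theorem 1

First let $G=Sp(V)$ or $SO(V)$, with $n=\lfloor N/2\rfloor$ and $B$ upper triangular. Put $\bar a=N+1-a$. The vector $e_a$ has weight $\epsilon_a$, where $\epsilon_{\bar a}=-\epsilon_a$.

For $SO_{2n}$, the diagram automorphism exchanges $c_+$ and $c_-$ and changes the sign of $\mu_n$. So we may assume that $\mu_n\ge0$ and $c_+\ge c_-$. The two sets counted by $c_\pm$ are initial intervals. Hence

$$\epsilon_a-\epsilon_n\in\Psi\ \Longrightarrow\ \epsilon_a+\epsilon_n\in\Psi.\tag{4}$$

In all three types, $\mu$ is now a partition.

### Step 1: flag conditions

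Let $F_a=\langle e_1,\dots,e_a\rangle$. We claim that there are integers $0\le m\le n$ and $b_1\le\dots\le b_m\le N-m$, with $b_i\ge i$, such that $\mathfrak u_\Psi$ is the set of $x\in\mathfrak g$ satisfying

$$xF_{b_i}\subset F_{i-1}\quad(1\le i\le m),\qquad xF_{N-m}\subset F_m.\tag{5}$$

The positive roots are the weights $\epsilon_a+\epsilon_c$ with $a\le c$ and $a+c\le N$, where $a=c$ is excluded in the orthogonal case. Such a root corresponds to the matrix entries $x_{a\bar c}=\pm x_{c\bar a}$. Let $\mathsf D$ be the smallest symmetric Young diagram containing the cells $(a,c)$ of all roots in $\Psi$.

Every root whose cell $(a',c')$ lies in $\mathsf D$ belongs to $\Psi$. Indeed, some root of $\Psi$ has a cell $(a,c)$ with $a'\le a$ and $c'\le c$. Lower $a$ to $a'$, and then $c$ to $c'$, in unit steps. Each step adds a simple root, except for the step from $n+1$ to $n$ in type D. That step is covered by (4).

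Thus $\mathfrak u_\Psi$ is defined in $\mathfrak g$ by $x_{a\bar c}=0$ for $(a,c)\notin\mathsf D$. Let $m$ be the number of diagonal cells of $\mathsf D$, let $d_i$ be the length of row $i$, and put $b_i=N-d_i$. Up to symmetry, the cells outside $\mathsf D$ are those with $a\ge i$ and $c>d_i$ for some $i\le m$, and those with $a,c>m$. These are exactly the conditions (5).

Let $Y$ be the variety of pairs $(F,x)$, where $F$ is any complete flag with $F_{N-a}=F_a^\perp$ and $x\in\mathfrak g$ satisfies (5). Then $Y=Y_\Psi$, except for $SO_{2n}$, where $Y$ consists of two disjoint copies of $Y_\Psi$. Setting $\mu_{n+1}=0$, we have

$$L_\mu=\bigotimes_{a=1}^n(\det F_a)^{-(\mu_a-\mu_{a+1})}.$$

### Step 2: a tower

Put $b_0=0$. For $0\le i\le m$, let $P_i$ be the stabilizer of the lattices $M_a^\circ$ with $i\le a\le b_i$. In particular $P_0=\mathbf G$. A point of the corresponding tower $Z$ is a sequence of affine flags $(M^0,\dots,M^m)$ such that

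$$M^0_0=\Lambda,\qquad M^i_a=M^{i-1}_a\quad(1\le i\le m,\ \ i\le a\le b_i).$$

For $0\le a\le N-m$, put $\Lambda_a=M_a^{\min(a,m)}$. These lattices form an increasing chain starting at $\Lambda_0=\Lambda$. Define the dominant line bundle

$$\mathcal L=\bigotimes_{a=1}^nf_{\min(a,m)}^*D_a^{\,\mu_a-\mu_{a+1}}.$$

Since $\Lambda\subset M^m_m\subset M^m_{N-m}$, we have $\mathcal U(M^m)\subset\mathcal H_0$. So we may take $E=\mathcal H_0/\mathcal H_c$. Using the map $x\mapsto h_x$, put

$$\widetilde Y=\mathcal U_Z\times_E\mathfrak g=\{(M^\bullet,x)\in Z\times\mathfrak g:\ h_x\in\mathcal U(M^m)\}.$$

At every point of $\widetilde Y$, the determinant of $h_x$ has order at least $N$. Hence $x$ is nilpotent and $h_x\in\mathcal H^\circ$.

The map $\mathcal U_Z\to E$ and the bundle $\mathcal L$ are equivariant for a finite-dimensional quotient $\overline{\mathbf G}$ of $\mathbf G$. So the pullback of $\mathcal U_Z$ along $\overline{\mathbf G}\times\mathfrak g\to E$ is $\overline{\mathbf G}\times\widetilde Y$. By Lemma 5, this base change is smooth wherever $x$ is nilpotent.

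It follows that $\widetilde Y$ is smooth. By Theorem 12 and flat base change, $\mathcal L$ has no higher direct images under $\widetilde Y\to\mathfrak g$. Since $\mathfrak g$ is affine,

$$H^{>0}(\widetilde Y,\mathcal L)=0.\tag{6}$$

### Step 3: a surjection onto $Y$

Let $x$ be nilpotent. For a lattice $M$, write $M^\vee=\{u:h_x(u,M)\subset\mathbb O\}$. Then $\Lambda^\vee=(z-x)^{-1}\Lambda$. If $M$ has index $a$, then $M^\vee$ has index $N-a$.

Taking the coefficient of $z^{-1}$ gives an isomorphism $\theta:\Lambda^\vee/\Lambda\to V$, with inverse $v\mapsto(z-x)^{-1}v$. It satisfies

$$\theta(zu)=x\,\theta(u),\qquad \operatorname{Res}_{z=0}h_x(u,u')=-\langle\theta(u),\theta(u')\rangle .$$

So $\theta$ identifies lattices between $\Lambda$ and $\Lambda^\vee$ with $x$-stable subspaces of $V$. It takes dual lattices to orthogonal complements.

Let $(M^\bullet,x)\in\widetilde Y$. Comparing indices gives $(M^m_a)^\vee=M^m_{N-a}$. In particular $\Lambda_{N-m}=\Lambda_m^\vee\subset\Lambda^\vee$. Put $F_a=\theta(\Lambda_a)$ for $a\le N-m$, and $F_{N-a}=F_a^\perp$ for $a<m$. This is a complete flag with $F_{N-a}=F_a^\perp$ for all $a$.

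Fix $1\le i\le m$. For every $j$ with $i\le j\le\min(b_i,m)$ we have $j\le b_i\le b_j$. Hence $\Lambda_{b_i}=M^{i-1}_{b_i}$, and

$$z\Lambda_{b_i}=M^{i-1}_{b_i-N}\subset M^{i-1}_{i-1}=\Lambda_{i-1}.$$

Similarly $z\Lambda_{N-m}=M^m_{-m}\subset\Lambda_m$. So $(F,x)$ satisfies (5).

We obtain a projective morphism $\phi:\widetilde Y\to Y$. Since $\theta$ identifies the vector bundles $\Lambda_a/\Lambda$ and $\phi^*F_a$, we have $\phi^*L_\mu\cong\mathcal L$.

To see that $\phi$ is surjective, take $(F,x)\in Y$. The element $x$ is nilpotent and preserves $F$. Let $\Lambda_a$ be the lattice corresponding to $F_a$ under $\theta$. For $1\le i\le m$, condition (5) gives $\Lambda_{b_i}\subset z^{-1}\Lambda_{i-1}$. So the chain $\Lambda_{i-1}\subset\dots\subset\Lambda_{b_i}$ extends to an affine flag $M^{i-1}$.

It remains to construct $M^m$. Put $M^m_a=\Lambda_a$ for $m\le a\le N-m$. By (5), $z\Lambda_m^\vee\subset\Lambda_m$. The form $h_x \bmod z$ is a nondegenerate symmetric or skew form on the $2m$-dimensional space $\Lambda_m/z\Lambda_m^\vee$. Choose a complete self-orthogonal flag in this space. Its preimage defines $M^m_a$ for $-m\le a\le m$, with $h_x(M_a^m,M^m_{-a})\subset z\mathbb O$.

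Extend $M^m$ periodically. Then $h_x\in\mathcal U(M^m)$, and $(M^\bullet,x)$ is a point of $\widetilde Y$ over $(F,x)$.

### Step 4: descent

The map $\phi$ is a projective surjection onto a smooth variety in characteristic zero. Therefore $\mathcal O_Y\to R\phi_*\mathcal O_{\widetilde Y}$ has a left inverse.

To recall why, work over one component of $Y$. Resolve a subvariety of $\widetilde Y$ that is generically finite and surjective over it, obtaining $\psi:Y'\to Y$. The Jacobian and the trace give maps

$$\mathcal O_Y\to R\phi_*\mathcal O_{\widetilde Y}\to R\psi_*\mathcal O_{Y'}\to R\psi_*\omega_{Y'/Y}\to\mathcal O_Y.$$

Their composite is multiplication by $\deg\psi\neq0$.

By the projection formula, $H^i(Y,L_\mu)$ is a direct summand of $H^i(\widetilde Y,\mathcal L)$. It vanishes for $i>0$ by (6). This proves Theorem 1 for the symplectic and orthogonal groups.

### Step 5: $GL_n$

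Twisting by a power of the determinant, we may assume that $\mu_n\ge0$. The set $\Psi'=\Psi\cup\{\epsilon_a+\epsilon_c:a\le c\le n\}$ is a root ideal of $Sp_{2n}$. Fix $j\ge0$, and let $\mathcal E$ be the bundle on the flag variety of $Sp_{2n}$ induced by $S^j\mathfrak u_{\Psi'}^*\otimes\mathbb C_{-\mu}$. Let $p$ be the projection to the Lagrangian Grassmannian.

The symplectic case gives $H^{>0}(\mathcal E\otimes p^*\mathcal O(k))=0$ for all $k\ge0$. By Serre's theorem, $R^{>0}p_*\mathcal E=0$. So $\mathcal E$ has no higher cohomology on the fibre of $p$, which is the flag variety of $GL_n$.

As a module for the Borel subgroup of $GL_n$, the space $\mathfrak u_\Psi$ is a direct summand of $\mathfrak u_{\Psi'}$. Hence the bundle induced by $S^j\mathfrak u_\Psi^*\otimes\mathbb C_{-\mu}$ has no higher cohomology either. Summing over $j$ completes the proof of Theorem 1. ∎

## References

- [BH] H. Bao, X. He, *Product structure and regularity theorem for totally nonnegative flag varieties*, arXiv:2203.02137.
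- [BMP] J. Blasiak, J. Morse, A. Pun, *Demazure crystals and the Schur positivity of Catalan functions*, Invent. Math. 236 (2024), 483–547.
- [Bri] M. Brion, *Positivity in the Grothendieck group of complex flag varieties*, J. Algebra 258 (2002).
- [BK] M. Brion, S. Kumar, *Frobenius Splitting Methods in Geometry and Representation Theory*, Birkhäuser, 2005.
- [Bro1] B. Broer, *Line bundles on the cotangent bundle of the flag variety*, Invent. Math. 113 (1993).
- [Bro2] B. Broer, *Normality of some nilpotent varieties and cohomology of line bundles on the cotangent bundle of the flag variety*, in *Lie Theory and Geometry*, Birkhäuser, 1994.
- [Ch] L.-C. Chen, *Skew-linked partitions and a representation-theoretic model for k-Schur functions*, PhD thesis, UC Berkeley, 2010.
- [CY] T.-H. Chen, L. Yi, *Singularities of orbit closures in loop spaces of symmetric varieties*, arXiv:2310.20006.
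- [GHS] T. Graber, J. Harris, J. Starr, *Families of rationally connected varieties*, J. Amer. Math. Soc. 16 (2003).
- [GLS] W. Graham, S. J. Larson, A. San Miguel Malaney, *Functions on nilpotent orbit covers and birational geometry*, arXiv:2609.17272.
- [Gr] N. Grantcharov, *Cohomology on cotangent bundles of partial flag varieties in type A*, arXiv:2609.04670.
- [Ha] C. Hague, *Cohomology of flag varieties and the Brylinski–Kostant filtration*, J. Algebra 321 (2009).
- [Hi] V. Hinich, *On the singularities of nilpotent orbits*, Israel J. Math. 73 (1991).
- [Ka] S. Kato, *A geometric realization of Catalan functions*, arXiv:2301.00862.
- [KWY] A. Knutson, A. Woo, A. Yong, *Singularities of Richardson varieties*, Math. Res. Lett. 20 (2013).
- [Ko] J. Kollár, *Higher direct images of dualizing sheaves I*, Ann. of Math. 123 (1986).
- [KM] J. Kollár, S. Mori, *Birational Geometry of Algebraic Varieties*, Cambridge University Press, 1998.
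- [Ku] S. Kumar, *Kac–Moody Groups, their Flag Varieties and Representation Theory*, Birkhäuser, 2002.
- [KS] S. Kumar, K. Schwede, *Richardson varieties have Kawamata log terminal singularities*, arXiv:1203.6126.
- [Lu] G. Lusztig, *Green polynomials and singularities of unipotent classes*, Adv. Math. 42 (1981).
- [Ma] O. Mathieu, *Positivity of some intersections in $K_0(G/B)$*, J. Pure Appl. Algebra 152 (2000).
- [P1] D. Panyushev, *Rationality of singularities and the Gorenstein property for nilpotent orbits*, Funct. Anal. Appl. 25 (1991).
- [P2] D. Panyushev, *Generalised Kostka–Foulkes polynomials and cohomology of line bundles on homogeneous vector bundles*, Selecta Math. 16 (2010); arXiv:0904.3721.
- [Ri] R. W. Richardson, *Conjugacy classes in Lie algebras and algebraic groups*, Ann. of Math. 86 (1967).
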